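\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[all]{xy}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Setting}[Theorem]{Setting}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cA}{\mathcal{A}}
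\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\add}{\mathrm{add}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\act}{act}
\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tr}{tr}

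\title{Symmetric quiver varieties and super duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that symmetric quiver varieties are super dual to Nakajima quiver varieties. To a symmetric quiver and a collection $V$ of super vector spaces we attach a smooth variety $X_V$. It is the symmetric quiver variety when $V$ consists of odd lines, and a union of Nakajima varieties when $V$ is even. For every potential, the critical cohomology of $X_V$ is a polynomial functor of $V$, and stable envelopes are morphisms of functors. Hence, for a torus scaling the moment map, every critical $R$-matrix is a block of an $R$-matrix of Nakajima varieties. For zero potential, we determine the Lie superalgebra and the simple highest weight modules of any symmetric quiver from those of Maulik and Okounkov, and we obtain a super duality equivalence for Yangians of arbitrary quivers.
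\end{abstract}

\maketitle

\section{Introduction}

Maulik and Okounkov \cite{MO} used stable envelopes on Nakajima quiver varieties to attach an $R$-matrix, a Lie algebra and a Yangian to every quiver. Cao, Okounkov, Zhou and Zhou \cite{COZZ1,COZZ2} extended the construction to the critical cohomology of a \textit{symmetric quiver variety} $X$ with a potential
$$\sw\colon X\to\C,$$
where the Lie algebra becomes a Lie superalgebra. In \cite{COZZ} they found a generically finite cover of $X$ by a family of Nakajima varieties, and used it to carry geometric properties such as smallness over to $X$.

This leaves the question of how the two theories of $R$-matrices are related. We show that they are values of a single functor, on odd and on even vector spaces respectively. In Lie theory such a relation is called \textit{super duality}.

The tautological bundles on $X$ carry distinguished endomorphisms $x_e$, indexed by a set $\cE^{\add}$. There is one for each unpaired loop of the quiver, and one built from the moment map for each node. Choose a subset $E\subseteq\cE^{\add}$ and a collection $V=(V_e)_{e\in E}$ of super vector spaces with ordered homogeneous bases. We let $X_V$ parametrize points of $X$ together with $x_e$-invariant flags, whose steps are indexed by the basis of $V_e$, such that $x_e$ vanishes on the even steps. No condition is imposed on the odd steps.

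Let $\sT$ be a torus which preserves $\sw$ and scales each $x_e$, $e\in E$, with a nonzero weight $\hbar_e$. Let $\sA\cong\C^*$ be a subtorus which splits the framing in two (Setting \ref{setting}). We write $\cH(-)$ for $\sT$-equivariant critical cohomology with the $\hbar_e$ inverted.

\begin{Theorem}\label{main thm}
Let $X$ be a symmetric quiver variety, and let $E,\sT,\sA,\sw$ be as above.
\begin{enumerate}
\item Each $X_V$ is smooth, and is projective and semismall over the affinization of $X$. Moreover,
\begin{itemize}
\item if $V_e=\C^{0|1}$ for all $e$, then $X_V=X$;
\item if $E=\cE^{\add}$ and $V$ is even, then $X_V$ is a disjoint union of Nakajima varieties, for a quiver with a leg of length $\dim V_e-1$ for each $e$.
\end{itemize}
\item Each $X_V$ has stable envelopes. In the two cases above they are those of \cite{COZZ}, up to explicit signs, and those of \cite{MO}.
\item There are polynomial functors $\bF^{\sA},\bF$ and a morphism $\bS\colon\bF^\sA\to\bF$, all independent of $V$, which fit into a commutative diagram
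\begin{equation*}
\xymatrix{
\bF^\sA(V)\ar[r]^{\bS(V)}\ar[d]_{\cong} & \bF(V)\ar[d]^{\cong}\\
\cH(X_V^\sA)\ar[r]^{\Stab} & \cH(X_V)
}
\end{equation*}
for every $V$. The $R$-matrix of $X_V$ is likewise the value at $V$ of one morphism of functors.
\item In particular, the Lie superalgebra $\gl(V)=\bigoplus_e\gl(V_e)$ acts on $\cH(X_V)$ and commutes with the $R$-matrix. If $V$ is even and large enough, then the critical cohomology, the stable envelopes and the $R$-matrix of $X$ are those of $X_V$, restricted to the multiplicity space of a tensor product of exterior powers of the $V_e$.
\end{enumerate}
\end{Theorem}

The definitions are in \S\ref{sect def} and the proof is in \S\ref{sect proof}. It rests on two observations. The map from $X$ to the stack of conjugacy classes of $(x_e)$ is smooth, so Springer theory pulls back to $X$. And the stable envelope is the inverse of the leading term of equivariant localization, which makes it functorial for correspondences that need not be Lagrangian.

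Now take $E=\cE^{\add}$ and $\sw=0$. The $R$-matrices of $X_V$ define a Lie superalgebra $\fg(V)$ and a Yangian $\sY_V$. For odd lines these are the algebras of the symmetric quiver with zero potential. For the trivial quiver and the Jordan quiver they were computed in \cite{COZZ2}. The next two theorems express them, for all quivers, through the algebras of \cite{MO}.

\begin{Theorem}(Theorem \ref{thm lie})\label{intro lie}
There is a Lie algebra $\fn$ in the category of polynomial functors such that, for every $V$, the positive part of $\fg(V)$ is $\fn(V)$ and the negative part is its graded dual. For even $V$, $\fn(V)$ is the nilradical of the parabolic subalgebra of the Maulik--Okounkov Lie algebra determined by the legs.
\end{Theorem}

\begin{Theorem}(Theorems \ref{thm equiv}, \ref{thm simple})\label{intro mod}
The tensor categories of $\sY_V$-modules generated by the cohomology of the $X_V$ are equivalent to each other, for all $V$ whose members are infinite dimensional. For arbitrary values of the framing parameters, there is a graded polynomial functor $\bL$ such that, for every $V$, $\bL(V)$ is the simple highest weight $\sY_V$-module with those parameters.
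\end{Theorem}

Super duality for classical Lie superalgebras is due to Cheng, Lam and Wang \cite{CLW}, and for Kac--Moody superalgebras to Cheng, Kwon and Wang \cite{CKW}. In type $A$, Kwon and Lee \cite{KL} studied it for quantum affine algebras, and Lu and Mukhin \cite{LM} studied the Drinfeld functor for super Yangians. Rim\'anyi and Rozansky \cite{RR} obtained the $R$-matrix of $\gl_{1|1}$ from quiver-like varieties related to our simplest example. On the level of Betti numbers, the duality goes back to Hausel, Letellier and Rodriguez-Villegas \cite{HLV}. They found both Kac polynomials and Donaldson--Thomas invariants in isotypic components of the cohomology of Nakajima varieties with legs. We take the complete flag cover and the use of hyperbolic restriction from \cite{COZZ} and \cite{Nak2}. The passage from Springer sheaves to Schur functors follows \cite{BG}.

The results have two limits. Theorem \ref{main thm} reaches Nakajima varieties only for $E=\cE^{\add}$, which requires $\sT$ to scale the moment map. This excludes, for instance, the tori used for non-simply-laced Yangians. Also, Theorems \ref{intro lie} and \ref{intro mod} are proved only for zero potential.

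\section{Definitions of the varieties and the functors}\label{sect def}

\subsection{Symmetric quiver varieties}
Let $Q$ be a symmetric quiver. Fix a decomposition $Q_1=\cA\sqcup\cA^*\sqcup\cE$, where $b\mapsto b^*$ matches $\cA$ with oppositely directed arrows and $\cE$ consists of loops. For $\bv,\bd\in\bN^{Q_0}$, let $R(\bv,\bd)$ be the space of linear maps
$$X_b\colon\C^{\bv_{t(b)}}\to\C^{\bv_{h(b)}},\qquad A_i\colon\C^{\bd_i}\to\C^{\bv_i},\qquad B_i\colon\C^{\bv_i}\to\C^{\bd_i}\qquad(b\in Q_1,\ i\in Q_0).$$
A point is \textit{stable} if the images of the $A_i$ generate $\bigoplus_i\C^{\bv_i}$ under the $X_b$. The group $G=\prod_i\GL(\bv_i)$ acts freely on the stable locus. Put
$$X=X(\bv,\bd)=R(\bv,\bd)^s/G,\qquad Y=Y(\bv,\bd)=R(\bv,\bd)/\!\!/G.$$
Then $X$ is smooth and projective over $Y$. Its tautological bundles are denoted by $\cV_i$.

As in \cite[\S3.2]{COZZ}, let $\cE^{\add}=\cE\sqcup Q_0$. Each $e\in\cE^{\add}$ lies at a node $i(e)$. Define $x_e\in\End(\cV_{i(e)})$ by
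\begin{equation*}
x_\varepsilon=X_\varepsilon\quad(\varepsilon\in\cE),\qquad x_i=-\mu_i-\sum_{\varepsilon\in\cE,\ i(\varepsilon)=i}X_\varepsilon\quad(i\in Q_0),
\end{equation*}
where
$$\mu_i=\sum_{b\in\cA,\ h(b)=i}X_bX_{b^*}-\sum_{b\in\cA,\ t(b)=i}X_{b^*}X_b+A_iB_i$$
is the moment map of the arrows outside $\cE$.

\begin{Setting}\label{setting}
A torus $\sT$ acts on $R(\bv,\bd)$, by scaling the $X_b$ and by acting diagonally on the incoming and outgoing framing spaces. We fix the following.
\begin{itemize}
\item A subset $E\subseteq\cE^{\add}$ such that each $x_e$, $e\in E$, is homogeneous of some weight $\hbar_e\neq0$.
\item Decompositions $\bd=\bd'+\bd''$ and $\sT=\sT_0\times\sA$. Here $\sA=\C^*$ fixes the $X_b$, and acts on both framing spaces with weight $0$ on $\C^{\bd'}$ and weight $1$ on $\C^{\bd''}$. Its equivariant parameter is $u$.
\item A $\sT$-invariant regular function $\sw$ on $Y$. By \cite[Thm.~1.1(3)]{COZZ}, every regular function on $X$ comes from $Y$.
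\end{itemize}
\end{Setting}

For a smooth $\sT$-variety $M$ with a projective equivariant map $f\colon M\to Y$, put
$$K_M=f_*\C_M,\qquad \cH(M)=H^*_\sT(Y,\varphi_\sw K_M)[\hbar_e^{-1}:e\in E].$$
Up to a shift of degree, $\cH(M)$ is the critical cohomology of $M$ with the $\hbar_e$ inverted. For $\sw=0$ it is ordinary equivariant cohomology with the $\hbar_e$ inverted.

\subsection{Flags indexed by a super vector space}
Let $V=(V_e)_{e\in E}$ be finite dimensional super vector spaces with homogeneous bases $(\mathsf e_k)_{k\in I_e}$. We totally order $I=\bigsqcup_eI_e$ so that each $I_e$ is an interval. An index $k$ is called \textit{even} or \textit{odd} according to the parity of $\mathsf e_k$. Put $\bn=(n_e)_{e\in E}$ with $n_e=\bv_{i(e)}$. A \textit{weight} is an element $\ba=(a_k)\in\bN^I$ with $\sum_{k\in I_e}a_k=n_e$ for all $e$.

\begin{Definition}
The variety $X_V(\ba)$ parametrizes points of $X$ together with increasing flags $(\cF_k)_{k\in I_e}$ in $\cV_{i(e)}$, one for each $e\in E$, such that
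\begin{itemize}
\item the $k$-th successive quotient $\gr_k$ has dimension $a_k$;
\item $x_e$ preserves the flag, and induces zero on $\gr_k$ for every even $k\in I_e$.
\end{itemize}
We put $X_V=X_V(\bv,\bd)=\bigsqcup_\ba X_V(\ba)$.
\end{Definition}

When all indices are odd and all $a_k=1$, we write $\tX$ for $X_V(\ba)$. For $E=\cE^{\add}$ this is the cover constructed in \cite{COZZ}.

\subsection{Polynomial functors}
Put $\fS_\bn=\prod_e\fS_{n_e}$. It acts on $V^{\otimes\bn}=\bigotimes_eV_e^{\otimes n_e}$ with the Koszul sign rule. Let $\Bbbk$ be a commutative $\C$-algebra. A \textit{polynomial functor} of degree $\bn$ over $\Bbbk$ is a functor
$$V\mapsto(P\otimes V^{\otimes\bn})_{\fS_\bn},$$
where $P$ is a $\Bbbk[\fS_\bn]$-module, regarded as purely even. Morphisms are induced by module maps. A \textit{graded} polynomial functor is a direct sum of such functors over different degrees. The pointwise tensor product of functors corresponds to induction of modules.

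Evaluation at any $V$ is exact and symmetric monoidal. The module $P$ is the multilinear weight space of the value at $(\C^{n_e|0})_e$. This gives the following principle.

\begin{Lemma}\label{transfer}
A morphism of polynomial functors which vanishes for all even $V$ vanishes for all $V$.
\end{Lemma}

\section{Proof of Theorem \ref{main thm}}\label{sect proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
The four parts are established in this section as follows.

(1) is Proposition \ref{prop geometry} together with Proposition \ref{prop semismall}.

(2) follows from Proposition \ref{prop stab}, Remark \ref{rmk compare} and Definition \ref{def signs}.

(3) is Theorem \ref{thm functor}, and (4) is Remark \ref{rmk block}.
\end{proof}

\subsection{A smooth map to the stack of conjugacy classes}
Let $L=\prod_{e\in E}\GL(n_e)$ and $\fl=\Lie L$. The endomorphisms $x_e$ define a map
$$c\colon X\to[\fl/L].$$

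\begin{Lemma}\label{lem smooth}
The map $c$ is smooth.
\end{Lemma}

\begin{proof}
The torus plays no role here. Projections between products of the stacks $[\gl_n/\GL_n]$ are smooth, so we may assume $E=\cE^{\add}$. We must show that
$$R(\bv,\bd)^s\times L\to\fl,\qquad(z,g)\mapsto(g_ex_e(z)g_e^{-1})_e$$
is a submersion at $(z,1)$. Let $(\xi_e)\in\fl$ be orthogonal to the image of the differential under the trace form.

Varying $g$ gives $[\xi_e,x_e]=0$. Varying $X_\varepsilon$ gives $\xi_\varepsilon=\xi_{i(\varepsilon)}$ for $\varepsilon\in\cE$. So $\xi=(\xi_i)_{i\in Q_0}\in\Lie G$ commutes with the loops in $\cE$. Varying the remaining arrows gives $\sum_i\tr(\xi_i\,d\mu_i)=0$. Since $\mu$ is a moment map, $\xi$ fixes those arrows too. Thus $\xi$ fixes the stable point $z$, and $\xi=0$.
\end{proof}

\begin{Proposition}\label{prop geometry}
\begin{enumerate}
\item $X_V(\ba)$ is projective over $X$, and smooth of pure dimension $\dim X-\sum_{k\text{ even}}a_k^2$ if nonempty. In $\sA$-equivariant $K$-theory,
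\begin{equation}\label{tangent}
TX_V(\ba)=TX-\sum_{k\text{ even}}\End(\gr_k).
\end{equation}
\item $X_V(\bv,\bd)^\sA=\bigsqcup_{\bv'+\bv''=\bv}X_V(\bv',\bd')\times X_V(\bv'',\bd'')$.
\item If all $V_e=\C^{0|1}$, then $X_V=X$.
\item Let $E=\cE^{\add}$ and let $V$ be even, with all $V_e\neq0$. Let $Q_V$ be obtained from $(Q_0,\cA)$ by attaching a chain of $\dim V_e-1$ unframed nodes at $i(e)$, for each $e$. Then $X_V$ is the union of the Nakajima varieties of $Q_V$ with framing $\bd$ whose dimension vector restricts to $\bv$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\fl_\ba$ be the variety of elements of $\fl$ with flags as in the definition of $X_V(\ba)$. It is a vector bundle over a partial flag variety, and it is projective over $\fl$. The variety $X_V(\ba)$ is the base change of $[\fl_\ba/L]\to[\fl/L]$ along $c$, so it is smooth by Lemma \ref{lem smooth}. In the tangent bundle, the choice of flags contributes $\sum_{k<l}\Hom(\gr_k,\gr_l)$ for each $e$. Their invariance removes the same class, because the $x_e$ are $\sA$-invariant. The vanishing conditions remove the $\End(\gr_k)$ for even $k$. This proves (1).

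An $\sA$-fixed point of $X$ is the direct sum of the subrepresentations generated by $\C^{\bd'}$ and $\C^{\bd''}$. A fixed flag is one compatible with this sum. This proves (2), and (3) is immediate.

Part (4) is the usual description of a leg \cite[\S7]{Nak1}, see also \cite[\S3.3]{COZZ}. In a stable representation of the double of $Q_V$ with zero moment map, the outward maps along each leg are surjective, by induction from the far end. So the spaces on the leg are quotients $\cV_{i(e)}/\cF_k$. The relations on the leg say that the inward maps are all induced by one endomorphism $x_e$ which vanishes on every $\gr_k$. The relation at $i\in Q_0$ is $\mu_i+\sum_{i(e)=i}x_e=0$. The two stability conditions correspond.
\end{proof}

\subsection{Semismallness}
We call $M\to Y$ \textit{semismall} if $\dim M\times_YM\leqslant\dim M$, for $M$ of pure dimension. Equivalently, the points of $Y$ whose fibre has dimension $j$ form a set of dimension at most $\dim M-2j$. This property is preserved by products and by composition with a finite map.

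Let $W_\ba\subseteq\tX$ be the locus where the complete flags refine a point of $X_V(\ba)$. It is the base change along $c$ of a vector bundle over the flag variety of $L$, so it is smooth. We obtain a correspondence
\begin{equation}\label{corr}
\tX\xleftarrow{\ j\ }W_\ba\xrightarrow{\ p\ }X_V(\ba).
\end{equation}

\begin{Proposition}\label{prop semismall}
The map $X_V(\ba)\to Y$ is semismall. So is its restriction to every $\sA$-fixed component.
\end{Proposition}

\begin{proof}
Setting $V_e=\C^{0|1}$ for $e\notin E$, we may assume $E=\cE^{\add}$. Put
$$M=X_V(\ba),\qquad m=\sum_{k\text{ even}}a_k,\qquad\delta=\sum_{k\text{ even}}\binom{a_k}{2},\qquad|\bn|=\sum_en_e.$$
Then $\dim M=\dim X-m-2\delta$. Every fibre of $p$ has dimension at least $\delta$, so
$$\dim M\times_YM+2\delta\leqslant\dim W_\ba\times_YW_\ba.$$
Let $\tX_0\subseteq\tX$ be the locus where all $x_e$ are nilpotent. By Proposition \ref{prop geometry}, it is a Nakajima variety of dimension $\dim X-|\bn|$. It is semismall over its affinization (\cite{Kal}, as used in \cite[\S3.5]{COZZ}), and the affinization is finite over $Y$.

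Let $\C^*$ scale the loops in $\cE$ with weight $2$, and all other maps with weight $1$. This action contracts $Y$ to a point. By properness, each irreducible component of $W_\ba\times_YW_\ba$ meets the fibre over that point. In particular it meets the zero locus of the $|\bn|-m$ eigenvalues of the $x_e$ on the odd steps of the first factor. The characteristic polynomials of the $x_e$ are functions on $Y$, so this zero locus lies in $\tX_0\times_Y\tX_0$. Therefore
$$\dim W_\ba\times_YW_\ba\leqslant(|\bn|-m)+(\dim X-|\bn|)=\dim M+2\delta,$$
which proves the first claim.

The direct sum map $Y(\bv',\bd')\times Y(\bv'',\bd'')\to Y$ is finite, since it is a map of cones in which only the vertex maps to the vertex. The second claim now follows from Proposition \ref{prop geometry}(2).
\end{proof}

\subsection{Stable envelopes and correspondences}
Let $Y^+\subseteq Y$ be the attracting set of $\sA$, with inclusion $i$ and attraction map $\mathsf a\colon Y^+\to Y^\sA$. The \textit{hyperbolic restriction} \cite{Br} is $\Res=\mathsf a_*i^!$. All sheaves below are $\sT$-equivariant.

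\begin{Definition}
Let $M$ be a smooth $\sT$-variety of pure dimension with a projective equivariant map $f\colon M\to Y$. We call $M$ \textit{admissible} if every component $F\subseteq M^\sA$ is semismall over $Y$, and its normal bundle is a sum $N_F^+\oplus N_F^-$ of bundles of $\sA$-weights $1$ and $-1$, having the same rank $r_F$.
\end{Definition}

Each $X_V(\ba)$ is admissible, by Proposition \ref{prop semismall}, formula \eqref{tangent} and the symmetry of $Q$. For admissible $M$, put
$$K_M^\sA=\bigoplus_Ff_*\C_F[-2r_F].$$
By semismallness, $K_M^\sA[\dim M]$ is perverse.

Number the fixed components so that each $\bigcup_{l\leqslant j}\Attr(F_l)$ is closed in $M$. As in the proof of \cite[Prop.~5.3]{COZZ}, these closed sets give a filtration $K_1\to K_2\to\cdots$ of $\Res K_M$ with successive cones $f_*\C_{F_j}[-2r_{F_j}]$. Hence $\Res K_M[\dim M]$ is perverse too.

The connected group $\sA$ acts trivially on $Y^\sA$. So for shifts $K,K'$ of equivariant perverse sheaves on $Y^\sA$, we have
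\begin{equation}\label{poly}
\Hom^*_\sT(K,K')=\Hom^*_{\sT_0}(K,K')[u].
\end{equation}
Consider the natural maps
$$\Res K_M\to K_M|_{Y^\sA}\to\bigoplus_Ff_*\C_F.$$
Let $\rho_M$ be their composition, followed by division by the Euler classes $e(N_F^-)$, expanded in powers of $u^{-1}$. By \eqref{poly},
$$\rho_M=\sum_k\rho_ku^{-k},\qquad\rho_k\in\Hom_{\sT_0}(\Res K_M,K_M^\sA[2k]).$$
There are no morphisms of negative degree between perverse sheaves, so $\rho_k=0$ for $k<0$.

\begin{Proposition}\label{prop stab}
For admissible $M$, there is a unique morphism $S_M\colon K^\sA_M\to\Res K_M$ such that
$$\rho_M\circ S_M=1+O(u^{-1}).$$
It is an isomorphism.
\end{Proposition}

\begin{proof}
The restriction of $K_j$ to $F_l$ is zero for $l>j$, because the supports are disjoint. Near $F_j$, the closed set defining $K_j$ is the smooth variety $\Attr(F_j)$, whose normal bundle along $F_j$ is $N^-_{F_j}$. So the restriction to $F_j$ is the projection of $K_j$ to its last graded piece, followed by multiplication by $e(N^-_{F_j})$.

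Thus $\rho_0$ is filtered and induces the identity on graded pieces. It is therefore invertible, and the condition says that $S_M=\rho_0^{-1}$.
\end{proof}

Vanishing cycles commute with $\Res$. This gives a map
\begin{equation}\label{to cohomology}
H^*_\sT(Y^\sA,\varphi_\sw\Res K)\to H^*_\sT(Y,\varphi_\sw K),
\end{equation}
natural in $K$ \cite[\S5.2]{COZZ}. Through it, $S_M$ induces a map $\cH(M^\sA)\to\cH(M)$, which we also call $S_M$.

\begin{Remark}\label{rmk compare}
Morphisms $f_*\C_F[-2r_F]\to\Res K_M$ are the same as cycles $\Gamma$ of dimension $\frac12(\dim M+\dim F)$ in $f^{-1}(Y^+)\times_{Y^\sA}F$, see \cite[\S5]{Nak2} and \cite[Prop.~5.1]{COZZ}. The $F'$-component of $\rho_0\circ\Gamma$ is the coefficient of $(-u)^{r_{F'}}$ in the restriction of $\Gamma$ to $F'\times F$. It is a cycle of dimension $\frac12(\dim F+\dim F')$ supported on $\Gamma\cap(F'\times F)$.

For $M=X$, the stable envelope is the closure of the attracting set of the diagonal \cite[Thm.~4.3]{COZZ}. For this $\Gamma$ the above cycle is the diagonal if $F'=F$, and is zero otherwise by the dimension bound \cite[Lem.~4.4]{COZZ}. For a Nakajima variety, the above cycle is the Lagrangian residue of $\Gamma$, up to sign, and the stable envelope is constructed in \cite[\S3.5]{MO} by making the residues vanish for $F'\neq F$. So in both cases $S_M$ is the known stable envelope, normalized to restrict to $e(N_F^-)$ on $F$.
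\end{Remark}

The next proposition is modelled on \cite[Thm.~4.6.1]{MO}, which treats Lagrangian correspondences between symplectic resolutions.

\begin{Proposition}\label{prop residue}
Let $M_1,M_2$ be admissible, and let $M_1\xleftarrow{p_1}W\xrightarrow{p_2}M_2$ be equivariant maps over $Y$, with $W$ smooth and projective over $Y$. Suppose that the normal bundle of each component $Z\subseteq W^\sA$ has only the weights $\pm1$, with ranks $r_Z^\pm$ satisfying
$$r_Z^++r_Z^-=r_{F_1}+r_{F_2},\qquad\text{where }p_1(Z)\subseteq F_1,\ p_2(Z)\subseteq F_2.$$
Put $\Theta=p_{2*}p_1^*\in\Hom^*_\sT(K_{M_1},K_{M_2})$. Then
$$\Res(\Theta)\circ S_{M_1}=S_{M_2}\circ\Theta^\sA,\qquad\Theta^\sA=\sum_Z(-1)^{r_{F_1}-r_Z^-}(p_2|_Z)_*(p_1|_Z)^*.$$
\end{Proposition}

\begin{proof}
Let $\Sigma\subset H^*_\sT(\mathrm{pt})$ be the set of homogeneous polynomials which are monic in $u$. The equivariant cohomology of a $\sT$-variety without $\sA$-fixed points is annihilated by an element of $\Sigma$. So the restriction $K_W|_{Y^\sA}\to K_{W^\sA}$ becomes invertible after localizing morphisms at $\Sigma$. The Euler class $e(N_W)$ of the normal bundle of $W^\sA$ also becomes invertible. Hence so does the Gysin map from $K_{W^\sA}$ to $K_W|_{Y^\sA}$.

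Writing $N_1,N_2$ for the normal bundles of the fixed loci in $M_1,M_2$, we obtain the localization formula
$$(p_{2*}\,\cdot\,)|_{M_2^\sA}=e(N_2)\,p^\sA_{2*}\big(e(N_W)^{-1}(\,\cdot\,)|_{W^\sA}\big).$$
Indeed, both sides agree after precomposition with the Gysin map. It follows that
$$\rho_{M_2}\circ\Res(\Theta)=\Theta_{\mathrm{loc}}\circ\rho_{M_1},\qquad\Theta_{\mathrm{loc}}=e(N_2^+)\,p^\sA_{2*}\,e(N_W)^{-1}\,p_1^{\sA*}\,e(N_1^-).$$
A bundle of rank $r$ and weight $\pm1$ has Euler class $(\pm u)^r(1+O(u^{-1}))$. So the hypothesis on ranks gives $\Theta_{\mathrm{loc}}=\Theta^\sA+O(u^{-1})$. By Proposition \ref{prop stab},
$$S_{M_2}^{-1}\Res(\Theta)S_{M_1}=(\rho_{M_2}S_{M_2})^{-1}\,\Theta_{\mathrm{loc}}\,(\rho_{M_1}S_{M_1})=\Theta^\sA+O(u^{-1}).$$
The left side is a polynomial in $u$ by \eqref{poly}, so it equals $\Theta^\sA$.
\end{proof}

\subsection{The symmetric group action}
Let $\pi\colon\widetilde\fl\to\fl$ be the Grothendieck--Springer map. It is small, and is a Galois cover with group $\fS_\bn$ over the regular semisimple locus. So $\fS_\bn$ acts on $\pi_*\C$. Let $s$ be a simple transposition, and let $q$ be the map forgetting the corresponding subspace of the flag. Then
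\begin{equation}\label{reflection}
1+s=q^*q_*,
\end{equation}
because this holds over the regular semisimple locus.

By Lemma \ref{lem smooth}, base change along $c$ respects direct images and Gysin maps. So $\fS_\bn$ acts on $K_{\tX}$, and \eqref{reflection} holds there as well.

Let $\fS_\ba=\prod_k\fS_{a_k}\subseteq\fS_\bn$. Let $\chi_\ba$ be its character which is the sign on the even factors and trivial on the odd ones, and let $\epsilon_\ba\in\C[\fS_\ba]$ be the corresponding idempotent. The correspondence \eqref{corr} defines
$$D_\ba=p_*j^*\in\Hom_\sT^*(K_{\tX},K_{X_V(\ba)}),\qquad U_\ba=j_*p^*\in\Hom^*_\sT(K_{X_V(\ba)},K_{\tX}).$$

\begin{Lemma}\label{lem idempotent}
We have $D_\ba\epsilon_\ba=D_\ba$, $D_\ba U_\ba=c_\ba$ and $U_\ba D_\ba=c_\ba\epsilon_\ba$, where
$$c_\ba=\prod_{k\in I}a_k!\ \prod_{e\in E}\ \prod_{k\in I_e\text{ even}}(-1)^{\binom{a_k}2}\hbar_e^{a_k}.$$
Hence $D_\ba$ identifies $\cH(X_V(\ba))$ with the $\chi_\ba$-coinvariants of $\cH(\tX)$.
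\end{Lemma}

\begin{proof}
By base change along $c$, it suffices to prove the identities for $\widetilde\fl$ and $\fl_\ba$. We work equivariantly for $L\times(\C^*)^E$, where the torus scales the summands of $\fl$ with weights $\hbar_e$.

Morphisms between the two direct images on $\fl$, and their endomorphisms, are given by the equivariant Borel--Moore homology of the fibre products over $\fl$ \cite[\S8.6]{CG}. Each fibre product is stratified by vector bundles over $L$-orbits of pairs of flags. So its homology is free over the equivariant cohomology of a point. The fixed locus of $(\C^*)^E$ is the product of the two flag varieties. By localization, a morphism is therefore determined by its action on equivariant cohomology. This is the polynomial representation of \cite{Lus}.

The equivariant cohomology of $\widetilde\fl$ is $\C[y,\hbar]$, where the $y$ are the Chern classes of the successive quotients. That of $\fl_\ba$ is the subring of polynomials symmetric in each block. Let $s$ exchange the positions $j,j+1$ of the flag $e$, and let $g^s$ be the result of exchanging $y_j,y_{j+1}$ in $g$. By \eqref{reflection},
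$$(1+s)g=g+g^s+\hbar_e\frac{g-g^s}{y_{j+1}-y_j}.$$
The map $U_\ba$ is multiplication by the product of $y_j-y_l+\hbar_e$ over all pairs $j\leqslant l$ lying in a common even block. The map $D_\ba$ integrates over the flag variety in each even block, and pushes forward along the Grothendieck--Springer map in each odd block.

The Grothendieck--Springer map of $\gl_n$ has degree $n!$, and the Euler class of the cotangent bundle of its flag variety has integral $(-1)^{\binom n2}n!$. This gives $D_\ba U_\ba=c_\ba$.

Suppose $s$ lies in an odd block. Then $sU_\ba=U_\ba$, and $D_\ba s=D_\ba$ because $D_\ba$ factors through $q_*$ and $q_*q^*=2$. Suppose $s$ lies in an even block. The operator $1+s$ annihilates $y_j-y_{j+1}+\hbar_e$ and is linear over polynomials symmetric in $y_j,y_{j+1}$, so $(1+s)U_\ba=0$. Its values are symmetric in $y_j,y_{j+1}$, so $D_\ba(1+s)=0$. Thus $\epsilon_\ba U_\ba=U_\ba$ and $D_\ba\epsilon_\ba=D_\ba$.

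It follows that $\epsilon_\ba-c_\ba^{-1}U_\ba D_\ba$ is an idempotent. Its second term has rank $|\fS_\bn|/|\fS_\ba|$ over the equivariant cohomology of a point. The rank of $\epsilon_\ba$ can be computed at $\hbar=0$, where $\fS_\bn$ permutes the variables, and it is the same number. So the idempotent is zero.
\end{proof}

The same proof applies to a product $X(\bv',\bd')\times X(\bv'',\bd'')$, with the group $\fS_{\bn'}\times\fS_{\bn''}$. We mark objects attached to the two factors with one and two primes.

A \textit{shuffle} is an element $\omega\in\fS_\bn$ which, for each $e$, is increasing on the first $n'_e$ letters and on the last $n''_e$ letters. The fixed locus $\tX^\sA$ is a union of copies of $\tX'\times\tX''$, indexed by decompositions $\bv=\bv'+\bv''$ and shuffles $\omega$. On the copy $\omega$, the primed lines of the flag $e$ are in positions $\omega(1),\dots,\omega(n'_e)$. Let $\widetilde S_\omega$ be the restriction of $S_{\tX}$ to this copy.

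\begin{Lemma}\label{lem equivariant}
The map $\widetilde S_1$ is $(\fS_{\bn'}\times\fS_{\bn''})$-equivariant, and $\widetilde S_\omega=\omega\circ\widetilde S_1$ for every shuffle $\omega$.
\end{Lemma}

\begin{proof}
Let $s$ and $q$ be as in \eqref{reflection}. The source and target of $q$ are both of the form $X_V(\ba)$ with $V$ odd. By \eqref{tangent}, their fixed components have the same normal ranks as the components of $X^\sA$ below them. So Proposition \ref{prop residue} applies to $q^*$ and $q_*$, with all signs positive, and gives
$$s\circ S_{\tX}=S_{\tX}\circ(q^{\sA*}q^\sA_*-1).$$
If the two lines exchanged by $s$ belong to the same factor, then $q^{\sA*}q_*^\sA-1$ is the corresponding transposition of that factor. Taking $\omega=1$ gives the first claim. Otherwise $q^\sA$ maps the copies $\omega$ and $s\omega$ isomorphically onto the same variety, and $q^{\sA*}q_*^\sA-1$ exchanges them. The second claim follows by induction on the length of $\omega$.
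\end{proof}

\subsection{Functoriality in \texorpdfstring{$V$}{V}}
We first fix the signs. Put
$$\beta=\sum_{b\in\cA}\bv'_{t(b)}\bv''_{h(b)}+\bd'\cdot\bv''-\bv'\cdot\bv'',\qquad
\eta=\beta+\sum_{e\in E}\ \sum_{\substack{k<l\\k,l\in I_e}}a'_ka''_l+\sum_{\substack{k\leqslant l\\k,l\in I\text{ odd}}}a''_ka'_l.$$
The \textit{parity} of a weight is $|\ba|=\sum_{k\text{ odd}}a_k$.

\begin{Definition}\label{def signs}
The \textit{stable envelope} $\Stab=\Stab_{\bd',\bd''}\colon\cH(X_V^\sA)\to\cH(X_V)$ equals $(-1)^\eta S_{X_V(\ba'+\ba'')}$ on the part $X'_V(\ba')\times X''_V(\ba'')$ of the fixed locus. The \textit{$R$-matrix} is
$$\cR=\tau^{-1}\circ\Stab_{\bd'',\bd'}^{-1}\circ\Stab_{\bd',\bd''},$$
where $\tau$ exchanges the two factors and multiplies by $(-1)^{|\ba'||\ba''|}$.
\end{Definition}

Exchanging $\bd'$ and $\bd''$ amounts to passing to the opposite chamber. The inverse exists after localization at the set $\Sigma$ of Proposition \ref{prop residue}, since \eqref{to cohomology} then becomes an isomorphism. In the Nakajima case, $\eta$ is the rank of the attracting part of the polarization given by $\cA$, the maps $A_i$ and the outward arrows on the legs. So for $\sw=0$ we recover the stable envelopes and $R$-matrices of \cite{MO} for this polarization.

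Define polynomial functors of degree $\bn$ by
\begin{align*}
\bF(V)&=\big(\cH(\tX)\otimes\sgn\otimes V^{\otimes\bn}\big)_{\fS_\bn},\\
\bF^\sA(V)&=\bigoplus_{\bv'+\bv''=\bv}\big(\cH(\tX'\times\tX'')\otimes\sgn\otimes V^{\otimes\bn'}\otimes V^{\otimes\bn''}\big)_{\fS_{\bn'}\times\fS_{\bn''}}.
\end{align*}
Write $t'\cdot t''\in V^{\otimes\bn}$ for the image of $t'\otimes t''$ under the Koszul isomorphism which concatenates the factors belonging to each $V_e$. By Lemma \ref{lem equivariant}, the formula
$$\bS[h\otimes t'\otimes t'']=(-1)^{\beta+\bn'\cdot\bn''}\,[\widetilde S_1(h)\otimes t'\cdot t'']$$
defines a morphism of polynomial functors $\bS\colon\bF^\sA\to\bF$. Finally, put $\mathsf e_\ba=\bigotimes_{k\in I}\mathsf e_k^{\otimes a_k}$.

\begin{Theorem}\label{thm functor}
The formulas
$$\Phi[h\otimes\mathsf e_\ba]=D_\ba(h),\qquad\Phi^\sA[h\otimes\mathsf e_{\ba'}\otimes\mathsf e_{\ba''}]=(D_{\ba'}\times D_{\ba''})(h)$$
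define isomorphisms $\Phi\colon\bF(V)\to\cH(X_V)$ and $\Phi^\sA\colon\bF^\sA(V)\to\cH(X_V^\sA)$. They satisfy
$$\Phi\circ\bS(V)=\Stab\circ\,\Phi^\sA.$$
Under $\Phi^\sA$, the $R$-matrix is the value at $V$ of an automorphism of $\Sigma^{-1}\bF^\sA$ which does not depend on $V$.
\end{Theorem}

\begin{proof}
The group $\fS_\ba$ acts on $\mathsf e_\ba$ by $\sgn\cdot\chi_\ba$. So the weight space $\bF(V)_\ba$ is the space of $\chi_\ba$-coinvariants of $\cH(\tX)$. By Lemma \ref{lem idempotent}, $\Phi$ is an isomorphism. The same argument applies to $\Phi^\sA$.

Let $\ba=\ba'+\ba''$. Let $\omega$ be the shuffle which sorts $\mathsf e_{\ba'}\cdot\mathsf e_{\ba''}$ and puts the primed letters first within each block. Then $\sgn(\omega)=(-1)^{\eta_1}$ and $\omega(\mathsf e_{\ba'}\cdot\mathsf e_{\ba''})=(-1)^{\eta_2}\mathsf e_\ba$, where
$$\eta_1=\sum_e\sum_{\substack{k<l\\k,l\in I_e}}a''_ka'_l,\qquad\eta_2=\sum_{\substack{k<l\\k,l\text{ odd}}}a''_ka'_l.$$
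By Lemma \ref{lem equivariant},
\begin{equation}\label{step one}
\Phi[\widetilde S_1(h)\otimes\mathsf e_{\ba'}\cdot\mathsf e_{\ba''}]=(-1)^{\eta_1+\eta_2}D_\ba\widetilde S_\omega(h).
\end{equation}

We now apply Proposition \ref{prop residue} to \eqref{corr}. Consider any fixed component $Z$ of $W_\ba$ lying over $X'_V(\ba')\times X''_V(\ba'')$. Let $F_1\subseteq\tX$ and $F_2\subseteq X_V(\ba)$ be the fixed components it maps to, and put $\eta_3=\sum_{k\text{ even}}a'_ka''_k$. By \eqref{tangent}, $r_{F_1}=r_{F_2}+\eta_3$.

In $\sA$-equivariant $K$-theory, $TW_\ba-p^*TX_V(\ba)$ is the sum of the line bundles $\Hom(\ell_j,\ell_l)$, over the successive quotients $\ell_j,\ell_l$ with $j<l$ in a common even block. Exactly $\eta_3$ of these have nonzero weight on $Z$. So $r_Z^++r_Z^-=2r_{F_2}+\eta_3=r_{F_1}+r_{F_2}$, as required.

The weight of $\Hom(\ell_j,\ell_l)$ is negative exactly when $\ell_j$ is doubly primed and $\ell_l$ is primed. This does not happen on the copy $\omega$, so there $r_Z^-=r_{F_2}$. The part of $W_\ba^\sA$ lying in this copy is $W'_{\ba'}\times W''_{\ba''}$. Hence
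\begin{equation}\label{step two}
D_\ba\widetilde S_\omega=(-1)^{\eta_3}S_{X_V(\ba)}\circ(D_{\ba'}\times D_{\ba''}).
\end{equation}
Expanding $\bn'\cdot\bn''=\sum_e\sum_{k,l\in I_e}a'_ka''_l$ gives
$$\beta+\bn'\cdot\bn''+\eta_1+\eta_2+\eta_3\equiv\eta\pmod 2.$$
So \eqref{step one} and \eqref{step two} prove that $\Phi\circ\bS(V)=\Stab\circ\,\Phi^\sA$.

The same identity holds with $\bd'$ and $\bd''$ exchanged, for the same $\Phi$. Under $\Phi^\sA$, the map $\tau$ is the exchange of $\tX'$ and $\tX''$ combined with the Koszul symmetry of $V^{\otimes\bn'}\otimes V^{\otimes\bn''}$. This is a morphism of functors, and the last claim follows.
\end{proof}

\begin{Remark}\label{rmk block}
Let $P$ be an $\fS_\bn$-module. The value of the associated functor at $(\C^{0|1})_e$ is the multiplicity space of $\sgn$ in $P$. By Schur--Weyl duality, this is also the multiplicity space of $\bigotimes_e\Lambda^{n_e}V_e$ in the value at any even $V$ with $\dim V_e\geqslant n_e$. For such $V$ we get
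$$\cH(X)\cong\Hom_{\gl(V)}\Big(\bigotimes_e\Lambda^{n_e}V_e,\ \cH(X_V)\Big),$$
and likewise for the fixed loci. By Theorem \ref{thm functor}, these isomorphisms respect stable envelopes and $R$-matrices.
\end{Remark}

\section{The Lie superalgebra of a symmetric quiver}

\subsection{Definitions}
From now on $E=\cE^{\add}$ and $\sw=0$. Fix a torus $\sT_Q$ which scales the $X_b$ and the $B_i$, so that all $x_e$ have the same weight $\hbar\neq0$. Let $\Bbbk=\C(\Lie\sT_Q)$. We also work equivariantly for the maximal torus of $\prod_i\GL(\bd_i)$, whose equivariant parameters we call the \textit{framing parameters}.

The variety $\tX$ is smooth and projective over a cone, so it is equivariantly formal. Therefore the K\"unneth formula holds, and $\bF^\sA$ is a sum of tensor products of functors $\bF$. For any collection $\zeta$ of elements of $\Bbbk$, let
$$\bF_\bd(\zeta)=\bigoplus_\bv\bF_{\bv,\bd}(\zeta)$$
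be the graded polynomial functor over $\Bbbk$ obtained by setting the framing parameters equal to $\zeta$. We call $\bv$ the \textit{degree}. The part of degree zero is a line, spanned by the \textit{vacuum} $\vac$. Projection to this line is denoted by $\vac^*$.

Expanding at $u=\infty$ gives a series
$$\cR(u)=1+\frac{\hbar}{u}\,\br+O(u^{-2})$$
of endomorphisms of $\bF_{\bd'}(\zeta')\otimes\bF_{\bd''}(\zeta'')$. For even $V$, it has this form and satisfies the Yang--Baxter equation by \cite[Ch.~4]{MO}. By Theorem \ref{thm functor} and Lemma \ref{transfer}, the same holds for all $V$, with Koszul signs.

As auxiliary space we take the sum $\bA=\bigoplus_{i\in Q_0}\bF_{\delta_i}(0)$ over the one-dimensional framings. For a homogeneous vector $x\in\bA(V)$ and a homogeneous covector $\lambda$, put
$$T_{\lambda,x}(u)=(\lambda\otimes1)\,\cR(u)\,(x\otimes-).$$
We regard this as a family of series of operators, one on each $\bF_\bd(\zeta)(V)$.

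\begin{Definition}
The space $\fg(V)$ is the span of the coefficients of $u^{-1}$ in the $T_{\lambda,x}(u)$. Its part which changes the degree by $\alpha\in\mathbb Z^{Q_0}$ is denoted by $\fg(V)_\alpha$.
\end{Definition}

The classical Yang--Baxter equation makes $\fg(V)$ a Lie superalgebra. For $V_e=\C^{0|1}$ this is the construction of \cite{COZZ2} for $Q$ with zero potential, with the fundamental framings as auxiliary data and with our choice of signs.

We recall what we need from \cite[\S5.3]{MO}. Let $V$ be even, and let $\fg^{\mathrm{MO}}$ be the Lie algebra of the quiver $Q_V$. Every root $\gamma$ is positive or negative, and has finite multiplicity. The operator $\br$ is given by a symmetric invariant tensor of $\fg^{\mathrm{MO}}$. Its off-diagonal components are the sums $\sum_jf_j\otimes e_j$ over dual bases of $\fg^{\mathrm{MO}}_{-\gamma}$ and $\fg^{\mathrm{MO}}_\gamma$. For $\gamma>0$ we have $[f_j,e_l]=\delta_{jl}h_\gamma$, where $h_\gamma$ acts on the vacuum of framing $\bd$ by $\pm\gamma\cdot\bd$. The sign depends only on conventions.

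\subsection{Comparison with the Maulik--Okounkov Lie algebra}

\begin{Theorem}\label{thm lie}
There is a Lie algebra $\fn=\bigoplus_{\alpha\in\bN^{Q_0}\setminus0}\fn_\alpha$ in graded polynomial functors with the following properties.
\begin{enumerate}
\item For even $V$, $\fn_\alpha(V)$ is the sum of the root spaces $\fg^{\mathrm{MO}}_\gamma$ with $\gamma|_{Q_0}=\alpha$, and the brackets agree.
\item For all $V$, there is an isomorphism of Lie superalgebras $\bigoplus_{\alpha>0}\fg(V)_\alpha\cong\fn(V)$. Moreover $\fg(V)_{-\alpha}\cong\fn_\alpha(V)^*$ for $\alpha>0$, and $\fg(V)_\alpha=0$ if $\alpha$ has entries of both signs.
\item For all $V$ and $k$, the Lie superalgebra homology is $H_k(\fn(V))=H_k(\fn)(V)$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\bF$ be any of the $\bF_\bd(\zeta)$. Let $\br^\alpha$ be the component of $\br$ on $\bA\otimes\bF$ which raises the degree in $\bF$ by $\alpha$. If $\alpha$ has entries of both signs, then $\br^\alpha=0$ for even $V$, and hence for all $V$.

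Let $\alpha>0$, and choose a node $i$ with $\alpha_i\neq0$. Write $\bA_{\alpha,i}$ for the part of $\bF_{\delta_i}(0)$ of degree $\alpha$, and $\vac$ for the vacuum of $\bF_{\delta_i}(0)$. For even $V$ we have $\br^\alpha=\sum_jf_j\otimes e_j$, where $(e_j)$ is a basis of the space in (1). Furthermore
\begin{equation}\label{pairing}
f_je_l\,\vac=\kappa\,\delta_{jl}\,\vac,\qquad\kappa=\pm\alpha_i\neq0.
\end{equation}
Define morphisms of functors
\begin{align*}
\act&\colon\bA_{\alpha,i}\otimes\bF\to\bF,&\act(x\otimes y)&=\kappa^{-1}(\vac^*\otimes1)\,\br^\alpha(x\otimes y),\\
\Delta&\colon\bA\to\bA\otimes\bA_{\alpha,i},&\Delta(x)&=\br^\alpha(x\otimes\vac).
\end{align*}
Let $\fn_\alpha\subseteq\bA_{\alpha,i}$ be the image of $x\mapsto\act(x\otimes\vac)$.

For even $V$, formula \eqref{pairing} shows that $\fn_\alpha(V)$ has the basis $e_l\,\vac$, and that $\act(e_l\,\vac\otimes y)=e_ly$. Hence the following statements hold for even $V$.
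\begin{itemize}
\item The map $x\mapsto\act(x\otimes\vac)$ is the identity on $\fn_\alpha$.
\item The image of $\Delta$ lies in $\bA\otimes\fn_\alpha$.
\item $\br^\alpha=(1\otimes\act)\circ(\Delta\otimes1)$.
\end{itemize}
By Lemma \ref{transfer}, they hold for all $V$. The last two show that every element of $\fg(V)_\alpha$ has the form $\act(x\otimes-)$ with $x\in\fn_\alpha(V)$. Conversely, each such operator is a matrix coefficient of $\br$. The first statement shows that it determines $x$. So $\fg(V)_\alpha\cong\fn_\alpha(V)$.

For the negative part, consider $\Delta'\colon\bF\to\bA_{\alpha,i}\otimes\bF$, $y\mapsto\br^{-\alpha}(\vac\otimes y)$. For even $V$ it is $y\mapsto\sum_je_j\,\vac\otimes f_jy$. So its image lies in $\fn_\alpha\otimes\bF$, and $\br^{-\alpha}$ is obtained by applying $\Delta'$ and letting the factor $\fn_\alpha$ act on $\bA$. Also, \eqref{pairing} gives $\Delta'(x)=\kappa\,x\otimes\vac$ for $x\in\fn_\alpha$. These statements again hold for all $V$. They show that contraction with $\Delta'$ is an isomorphism from $\fn_\alpha(V)^*$ to $\fg(V)_{-\alpha}$.

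To define the bracket on $\fn_\alpha\otimes\fn_{\alpha'}$, form the commutator of the two actions, using the symmetry of the tensor product of functors, and apply it to the vacuum chosen for $\alpha+\alpha'$. For even $V$, the result lies in $\fn_{\alpha+\alpha'}$ and acts on each $\bF$ as the commutator. By Lemma \ref{transfer}, for every $V$ it lies in $\fn_{\alpha+\alpha'}$ and acts as the supercommutator. This proves (1) and (2).

The Chevalley--Eilenberg complex of $\fn$ is a complex of graded polynomial functors. Evaluation is exact and symmetric monoidal, which proves (3).
\end{proof}

\begin{Remark}\label{rmk formula}
The multiplicity of $\Lambda^n$ in a polynomial representation of degree $n$ is an alternating sum of weight multiplicities, over the compositions of $n$. Thus, for a polynomial functor $\mathbb P$ of degree $\bn$ with finite dimensional values,
\begin{equation}\label{alternating}
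\dim\mathbb P\big((\C^{0|1})_e\big)=\sum_\ba(-1)^{|\bn|-\ell(\ba)}\dim\mathbb P\big((\C^{n_e|0})_e\big)_\ba.
\end{equation}
Here $\ba$ runs over tuples of compositions of the $n_e$ into positive parts, and $\ell(\ba)$ is the total number of parts.

By \cite{BD,SV}, $\dim\fg^{\mathrm{MO}}_\gamma$ is the value at $1$ of the Kac polynomial. So \eqref{alternating} computes every root multiplicity of the Lie superalgebra of $Q$. By the same papers and \cite{DHS}, $\fg^{\mathrm{MO}}$ is a generalized Kac--Moody algebra. Part (3), with $k=1,2$, expresses the generators and relations of $\fn(V)$ through those of a parabolic nilradical of this algebra.
\end{Remark}

\section{Super duality for Yangians}

\subsection{The equivalence of categories}
We now also allow $V_e$ to have a countable basis. Then $X_V$ is a union over finitely supported weights, and $\gl(V)$ consists of finite matrices. Theorem \ref{thm functor} remains true, since each weight involves only finitely many basis vectors.

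Call a functor \textit{standard} if it is a finite direct sum of finite tensor products of the $\bF_\bd(\zeta)$. For standard $\bF$, the series $\cR(u)$ acts on $\bA\otimes\bF$, by the rule $\cR_{13}(u)\cR_{12}(u)$ for tensor products.

\begin{Definition}
The \textit{Yangian} $\sY_V$ is generated by $\gl(V)$ and the coefficients of the $T_{\lambda,x}(u)$, acting on the values at $V$ of all standard functors. The category $\cO_V$ consists of the $\sY_V$-module subquotients of these values.
\end{Definition}

A subfunctor $\bU$ of a standard functor is \textit{$\cR$-stable} if the coefficients of $\cR(u)$ preserve $\bA\otimes\bU$. Let $\cO$ be the category of quotients $\bU/\bU'$ of $\cR$-stable subfunctors. Its morphisms are the morphisms of functors which commute with $\cR(u)$.

\begin{Theorem}\label{thm equiv}
Evaluation is an exact tensor functor $\cO\to\cO_V$. It is an equivalence if every $V_e$ is infinite dimensional. In particular, the categories $\cO_V$ for $V_e=\C^{\infty|0}$ and for $V_e=\C^{0|\infty}$ are tensor equivalent.
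\end{Theorem}

\begin{proof}
The first claim follows from Theorem \ref{thm functor}. Suppose that every $V_e$ is infinite dimensional. By \cite{Ser,BR}, the values at $V$ of the simple polynomial functors are nonzero, absolutely simple and pairwise non-isomorphic $\gl(V)$-modules. So evaluation is fully faithful into $\gl(V)$-modules, and every $\gl(V)$-submodule of $\bF(V)$ is $\bU(V)$ for a unique subfunctor $\bU$.

The space $\bU(V)$ is a $\sY_V$-submodule exactly when the maps $\bA\otimes\bU\to\bA\otimes(\bF/\bU)$ induced by $\cR(u)$ vanish at $V$. By faithfulness, this means that $\bU$ is $\cR$-stable. In the same way, a morphism of functors commutes with $\cR(u)$ exactly when its value at $V$ is $\sY_V$-linear.
\end{proof}

\subsection{Simple modules}
For finite dimensional $V$ evaluation is not faithful. Nevertheless it preserves the simple highest weight modules.

\begin{Theorem}\label{thm simple}
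For any $\bd$ and $\zeta$, the functor $\bF=\bF_\bd(\zeta)$ has a subquotient $\bL\in\cO$ such that, for every $V$, $\bL(V)$ is the simple subquotient of the $\sY_V$-module $\bF(V)$ containing the vacuum. For finite dimensional even $V$, it is the simple highest weight module of the Maulik--Okounkov Yangian of $Q_V$.
\end{Theorem}

\begin{proof}
The coefficients of $(\vac^*\otimes1)\cR(u)$, for the vacua of the summands of $\bA$, are morphisms $\bA\otimes\bF\to\bF$. Iterating them on the vacuum of $\bF$ gives morphisms $\bA^{\otimes m}\to\bF$ for $m\geqslant0$. Let $\bU$ be the sum of their images.

Similarly, the coefficients of $\cR(u)(\vac\otimes-)$ are morphisms $\bF\to\bA\otimes\bF$. Iterating them and then applying $\vac^*$ in $\bF$ gives morphisms $\bF\to\bA^{\otimes m}$ for $m\geqslant0$. Let $\bK$ be the intersection of their kernels. Each degree of $\bF$ has finite length, so both constructions commute with evaluation.

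Let $V$ be even and finite dimensional, and let $\sY^{\mathrm{MO}}$ be the Yangian of $Q_V$. By \cite[Thm.~5.5.1]{MO}, $\gr\sY^{\mathrm{MO}}\cong U(\fg^{\mathrm{MO}}[u])$. Under this isomorphism, if $\xi$ is the coefficient of $u^{-1}$ in $T_{\lambda,x}(u)$, then the coefficient of $u^{-k-1}$ is a lift of $\pm\xi u^k$.

So $\sY^{\mathrm{MO}}$ is spanned by products $y_+y_0y_-$, where the three factors are monomials in lifts of elements of $\fg^{\mathrm{MO}}[u]$ which raise, preserve and lower the degree, respectively. By the proof of Theorem \ref{thm lie}, we can choose the raising lifts among the coefficients of the series $T_{\vac^*,x}(u)$. Likewise we can choose the lowering lifts among those of $T_{\lambda,\vac}(u)$. The part of $\bF(V)$ of degree zero is the vacuum line. It follows that
$$\bU(V)=\sY^{\mathrm{MO}}\,\vac,\qquad\bK(V)=\{y:\vac^*(\sY^{\mathrm{MO}}y)=0\}.$$
These are submodules for every such $V$. By Lemma \ref{transfer}, $\bU$ and $\bK$ are $\cR$-stable. Put $\bL=\bU/(\bU\cap\bK)$. The last claim of the theorem follows from the displayed formulas.

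Now let $V$ be arbitrary. Then $\bU(V)$ and $\bK(V)$ are $\sY_V$-submodules. By construction, $\bU(V)$ is spanned by elements of $\sY_V$ applied to the vacuum, so the vacuum generates $\bL(V)$. Also by construction, every submodule annihilated by $\vac^*$ lies in $\bK(V)$. So a nonzero submodule of $\bL(V)$ is not annihilated by $\vac^*$. It is graded by degree because it is $\gl(V)$-invariant, and therefore contains the vacuum. Hence $\bL(V)$ is simple.
\end{proof}

Applied to $\bL$, formula \eqref{alternating} gives the characters of the simple modules of the symmetric quiver in terms of those of $Q_V$. No genericity of $\zeta$ is needed.

\begin{Example}
Let $Q$ have one node and $m$ loops, and take $\cA=\emptyset$. Then $Q_V$ is a star with $m+1$ legs.

For $m=0$ and $\bd=1$, we have $\bF_1(\zeta)(V)=\Bbbk\oplus V$. For $V=\C^{N|0}$ this is the vector representation of $\gl_{N+1}$, and $\cR$ is Yang's $R$-matrix. So $V=\C^{N|N'}$ gives Yang's $R$-matrix of $\gl_{N+1|N'}$. For $V=\C^{0|1}$ we recover $\gl_{1|1}$, as found in \cite{RR,COZZ2}.

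For $m=1$ and $\bd=1$, even $V$ gives a fundamental representation of type $A$, so
$$\bF_1(\zeta)(V)=\bigoplus_{v\geqslant0}\Lambda^vV_1\otimes\Lambda^vV_2,\qquad\fn(V)=V_1\otimes V_2.$$
On two odd lines, $\fn$ is an even line and $\bF_1(\zeta)$ has dimension one in each degree. This accounts for the appearance of $\gl_2$ and its infinite dimensional modules for the Jordan quiver in \cite{COZZ2}.

For $m\geqslant2$, the stars are wild once the legs are long enough. Theorems \ref{thm lie} and \ref{thm simple} then determine the Lie superalgebra and the simple highest weight modules of the $m$-loop quiver from the Maulik--Okounkov theory of these trees.
\end{Example}

\end{document}
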